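\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator\QI{QI}
\Declar\-eMathOperator\Homeo{Homeo}
\DeclareMathOperator\Comm{Comm}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\supp{supp}
\newcommand\bdy{\partial}
\newcommand\Gh{{\widehat G}}
\newcommand\Fb{{\bar F}}
\newcommand\E{{\mathbf E}}
\renewcommand\P{{\mathbf P}}
\newcommand\Z{{\mathbf Z}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Maximally symmetric geometries for rigid hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Call a hyperbolic group \emph{rigid} if its boundary is connected and has no cut pair. We show that every rigid group $G$ has one best model geometry. There is a locally compact group $\Gh$ which receives every locally compact group having $G$ as a uniform lattice, and which contains the abstract commensurator of $G$. Mostow rigidity holds for the uniform lattices of $\Gh$. A single space, either a rank one symmetric space or a locally finite graph, is a model geometry for all groups that are commensurable to $G$, share some model geometry with $G$, or are uniformly measure equivalent to $G$.
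\end{abstract}

\section{Introduction}

A finitely generated group $G$ has many \emph{model geometries}, that is, proper metric spaces on which it acts properly and cocompactly by isometries. Some are more symmetric than others, and two questions arise:
\begin{enumerate}
\item Does $G$ have a most symmetric model geometry, and is its symmetry group unique?
\item Does one space serve for all the groups that are commensurable to $G$ or share some model geometry with $G$?
\end{enumerate}
For a uniform lattice in a rank one Lie group, other than a Fuchsian group, the symmetric space answers both questions, by the theorems of Mostow \cite{Mostow} and Furman \cite{Furman}. Free groups behave in the opposite way. Mosher, Sageev and Whyte \cite{MSW} showed that the virtually free groups have infinitely many inequivalent maximally symmetric model geometries, and no common one.

We show that the flexibility of free groups is caused by their splittings, and that every hyperbolic group without small splittings behaves like a Mostow rigid lattice. Say that a nonelementary hyperbolic group $G$ is \emph{rigid} if $\bdy G$ remains connected after the removal of at most two points. By Bowditch \cite{Bowditch}, a one-ended hyperbolic group is rigid unless it splits over a two-ended subgroup or is virtually a surface group. In particular $G$ is rigid if $\bdy G$ is a Menger curve, a Sierpi\'nski carpet, or a sphere of dimension at least two.

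\paragraph{Statements of results}
We identify the quasi-isometry group $\QI(G)$ with its image in $\Homeo(\bdy G)$, and give it the topology of uniform convergence. A subgroup is \emph{uniform} if its elements are represented by quasi-isometries with common constants. Locally compact groups are assumed to be second countable.

\begin{theorem}[Maximal symmetry]
\label{TheoremMaximal}
Let $G$ be a rigid hyperbolic group. Among the uniform subgroups of $\QI(G)$ that contain the image of a finite index subgroup of $G$, there is one, $\Gh$, which contains all the others. Moreover:
\begin{enumerate}
\item $\Gh$ is locally compact, and $G\to\Gh$ is discrete and cocompact with finite kernel.
\item Let $L$ be locally compact, and let $G\to L$ be discrete and cocompact with finite kernel. Then $G\to\Gh$ factors through a unique continuous homomorphism $L\to\Gh$, and its kernel is compact.
\item $\Gh$ contains the image of the abstract commensurator $\Comm(G)$.
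\item Either $\Gh$ is the isometry group of a rank one symmetric space $Y$, or $\Gh$ is totally disconnected and acts faithfully, properly and cocompactly on a connected locally finite graph $Y$.
\end{enumerate}
\end{theorem}

By (2), $\Gh$ is maximally symmetric in the sense of \cite{MSW}: it is not a proper, closed, cocompact subgroup of any locally compact group without compact normal subgroups. Unlike the maximally symmetric groups of trees, it is determined by $G$.

Say that $G$ and $G'$ are \emph{measurably quasi-isometric} if the set of boundary maps of quasi-isometries $G\to G'$ carries a nonzero Borel measure which is invariant under both groups and has finite covolume for each. Commensurable groups have this property. So do groups that are uniformly measure equivalent in the sense of Shalom \cite{Shalom}, as one sees by pushing forward the measure of the coupling.

\begin{theorem}[Common model geometry and Mostow rigidity]
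\label{TheoremMostow}
Let $G$, $\Gh$ and $Y$ be as above.
\begin{enumerate}
\item For a finitely generated group $G'$ the following are equivalent:
\begin{itemize}
\item[(a)] $G'$ and $G$ have a common model geometry.
\item[(b)] $G'$ is hyperbolic and measurably quasi-isometric to $G$.
\item[(c)] $G'$ has a discrete, cocompact representation in $\Gh$ with finite kernel.
\item[(d)] $Y$ is a model geometry for $G'$.
\end{itemize}
\item Every isomorphism between two uniform lattices of $\Gh$ is conjugation by an element of $\Gh$.
\end{enumerate}
\end{theorem}

Thus, among rigid groups, having a common model geometry is an equivalence relation, and each class acts on one space. We also obtain a counterpart of Margulis's commensurator dichotomy. Following Margolis, Shepherd, Stark and Woodhouse \cite{MSSW}, a group is \emph{graphically discrete} if each locally finite graph which is a model geometry for it has compact-by-discrete automorphism group.

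\begin{corollary}
\label{CorollaryCommensurator}
Let $G$ be rigid with no nontrivial finite normal subgroup. Either $G$ has finite index in $\Comm(G)$, or $\Comm(G)$ is dense in a nondiscrete locally compact group having $G$ as a uniform lattice. If $Y$ is a graph, then $G$ is graphically discrete if and only if $\Gh$ is discrete. In that case $G$ has finite index in $\Comm(G)=\Gh$.
\end{corollary}

These results come from one statement about measures.

\begin{theorem}[Rigidity of invariant measures]
\label{TheoremMeasures}
Let $G$ be a rigid hyperbolic group. There is a closed uniform subgroup $\Gh<\QI(G)$ which supports every Borel measure on $\QI(G)$ that is invariant, with finite covolume, under both left and right multiplication by $G$.
\end{theorem}

Some hypothesis on splittings is needed. Theorem~\ref{TheoremMaximal} forces $\Out(G)$ to be finite, so it fails for free groups, for surface groups, and for groups with a Dehn twist of infinite order.

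Earlier cases of Theorem~\ref{TheoremMaximal} rest on a knowledge of the whole group $\QI(G)$. This is available for rank one lattices (see \cite{Pansu}, \cite{Furman} and their references), for right-angled Fuchsian buildings \cite{BourdonPajot}, and for other special families such as those in \cite{KapovichKleiner} and \cite{MSSW}. For real hyperbolic lattices, Theorem~\ref{TheoremMeasures} follows from the work of Bader, Furman and Sauer on integrable measure equivalence \cite{BFSIntegrable}. For a general rigid group, the finiteness of $\Out(G)$ is due to Paulin \cite{Paulin}, and Lazarovich \cite{Lazarovich} proved that isomorphic finite index subgroups have equal index. It is asked in \cite{MSSW} whether $\QI(G)$ is itself uniform whenever $G$ is rigid and is not a rank one lattice. We do not answer that question. Theorem~\ref{TheoremMeasures} proves uniformity for the part of $\QI(G)$ that carries invariant measures, and this is the part which governs commensurators and model geometries.

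The proof of Theorem~\ref{TheoremMeasures} has three steps. In Section~\ref{SectionShortening} we show that an invariant random quasi-isometry can be moved a finite distance so that the $L^p$ norm of its stretch is bounded by a constant depending only on $G$. This is the only step that uses the absence of cut pairs. It is a measured version of the finiteness arguments of Delzant \cite{Delzant} and Lazarovich \cite{Lazarovich}, and its main tool is a form of the ``magic lemma'' of Benjamini and Schramm \cite{BenjaminiSchramm}, which Hutchcroft \cite{Hutchcroft} adapted to hyperbolic graphs. We also recall, without having been able to consult it, a preprint of Lazarovich, Krishna and Mj on the average distortion of commensurators of rigid, residually finite hyperbolic groups. That case of Proposition~\ref{PropositionShort}, with $p=1$, should be credited to them.

In Section~\ref{SectionReading} we deduce that the inverse boundary map is continuous off a set of small measure, with a modulus depending only on $G$. In Section~\ref{SectionGroup} we apply this to all convolution powers of the measure at once. Furstenberg's martingale argument \cite{Furstenberg} then produces a Haar measure, much as tight convolution powers on a group produce a compact subgroup.

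\section{Preliminaries}

Throughout, $G$ is a rigid hyperbolic group. Dividing by the maximal finite normal subgroup changes neither $\QI(G)$ nor the theorems, so we assume that $G$ acts faithfully on $\bdy G$.

\subsection{Hyperbolic geometry}
Fix a finite symmetric generating set $S$, with word metric $d$. The letter $C$ denotes constants depending only on $G$ and $S$. The Gromov product $(u|v)_x$ is extended upper semicontinuously to $\bar G=G\cup\bdy G$, and we omit $x$ when $x=1$. Fix a visual metric $\varrho$ on $\bar G$, so that $\varrho(u,v)$ is comparable to $e^{-\kappa(u|v)}$ for $u\ne v$. We use these standard facts.
\begin{itemize}
\item Nearest point projection $\pi$ to a geodesic $\gamma$ is coarsely Lipschitz. If $d(\pi v,\pi v')>C$, then $[v,v']$ passes within $C$ of each point of $[\pi v,\pi v']$, and $d(v,v')\ge d(v,\gamma)+d(v',\gamma)$.
\item $\bdy G$ is locally connected \cite{BestvinaMess}, and carries no nonzero finite $G$-invariant measure.
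\item $G$ acts properly and cocompactly on the space $\Theta$ of distinct triples in $\bdy G$.
\item The simple random walk $(w_n)$ starting at $1$ satisfies $\mathrm{Prob}(w_n=x)\le q^n$ for some $q<1$. It converges to a point $w_\infty\in\bdy G$, whose law $\nu_0$ has no atoms \cite{Kaimanovich}.
\end{itemize}

\subsection{Locally compact groups}
By the Arzel\`a--Ascoli theorem, the closure of a uniform subgroup of $\QI(G)$ is uniform and locally compact, and it acts properly on $\Theta$. If it contains $G$, then $G$ is a uniform lattice in it. We also need two published theorems.

\begin{theorem}[Furman \cite{Furman}]
\label{TheoremFurman}
If $G$ is a uniform lattice in a locally compact group $L$, then the action of $G$ on $\bdy G$ extends to a continuous homomorphism $L\to\QI(G)$ with compact kernel and uniform image.
\qed\end{theorem}

\begin{theorem}[Bader--Furman--Sauer \cite{BFSEnvelopes}]
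\label{TheoremBFS}
If a one-ended hyperbolic group is a lattice in a locally compact group, then it is a uniform lattice.
\qed\end{theorem}

The second statement is a special case of \cite[Theorem A]{BFSEnvelopes}, whose hypotheses hold for nonelementary hyperbolic groups. Up to finite index and compact kernel, that theorem leaves three possibilities:
\begin{itemize}
\item An irreducible lattice in a semisimple Lie group. Since the lattice is one-ended and contains no $\Z^2$, it is then uniform.
\item An $S$-arithmetic lattice of higher rank, up to tree extension. Such a lattice contains $\Z^2$, so this does not occur.
\item A lattice in a totally disconnected group. It is uniform, because its finite subgroups have bounded order.
\end{itemize}

\subsection{Couplings and gauges}
A \emph{coupling} is a standard $\sigma$-finite measure space $(\Omega,\mu)$ with commuting measure preserving left and right actions of $G$, each having a fundamental domain of measure one, together with a measurable map $\omega\mapsto\phi_\omega\in\QI(G)$ such that $\phi_{g\omega h}=g\phi_\omega h$. The coupling is \emph{symmetric} if $\Omega=\QI(G)$, $\phi_\omega=\omega$, and $\mu$ is invariant under inversion.

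The \emph{product} of two couplings is the quotient of $\Omega\times\Omega'$ by $(\omega g,\omega')\sim(\omega,g\omega')$, with the map $\phi_\omega\phi_{\omega'}$. If $\mu$ is symmetric, the image in $\QI(G)$ of its $n$-fold product is a symmetric coupling $\mu^n$.

A \emph{gauge} is a measurable family of quasi-isometries $F_\omega\colon G\to G$, with boundary maps $\phi_\omega$, such that $F_{g\omega h}(x)=gF_\omega(hx)$. We usually suppress $\omega$, and speak of the \emph{source} and \emph{target} copies of $G$. Write $\P,\E$ for probability and expectation on $G\backslash\Omega$, and $\P',\E'$ for those on $\Omega/G$.

A \emph{source variable} satisfies $Q(g\omega h,x)=Q(\omega,hx)$, so its law under $\P$ does not depend on $x$. A \emph{target variable} satisfies $Q(g\omega h,y)=Q(\omega,g^{-1}y)$, so its law under $\P'$ does not depend on $y$. If $m\ge0$ and $m(g\omega h,x,y)=m(\omega,hx,g^{-1}y)$, we have the \emph{mass transport} formula
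\begin{equation}
\label{MassTransport}
\E\sum_y m(\omega,1,y)=\int_\Omega m(\omega,1,1)\,d\mu=\E'\sum_x m(\omega,x,1).
\end{equation}
Put
$$\ell_F(x)=\max_{a\in S}d\bigl(F(x),F(xa)\bigr),\qquad \|F\|_p=\bigl(\E\,\ell_F(1)^p\bigr)^{1/p}.$$
Gauges of two couplings compose to a gauge of the product. By Minkowski's inequality, $\|FF'\|_p\le|S|\,\|F\|_p\|F'\|_p$.

Every symmetric coupling has a gauge. Fix $\theta_0\in\Theta$, and choose a Borel fundamental domain $\Delta$ for the left action of $G$ on $\QI(G)$ such that $\Delta\theta_0$ is relatively compact. Define $F_\phi(x)$ by the condition $\phi x\in F_\phi(x)\Delta$. The distance from $F_\phi$ to a quasi-isometry representing $\phi$ is bounded in terms of the constants of the latter.

Given a gauge $F$ of a symmetric coupling, put $\Fb_\phi=F_{\phi^{-1}}$. This is a map from the target to the source. Inversion exchanges $F$ with $\Fb$, and $\P$ with $\P'$. When we need elements of $\Omega$ rather than cosets, we \emph{normalize} by $F(1)=1$ under $\P$, and by $\Fb(1)=1$ under $\P'$.

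The following observation is standard; compare \cite{BFSIntegrable}.

\begin{lemma}
\label{LemmaUnique}
Two measurable maps $\phi,\phi'\colon\Omega\to\Homeo(\bdy G)$ which are equivariant for both actions agree almost everywhere.
\end{lemma}

\begin{proof}
The law of $\psi=\phi^{-1}\phi'$ under $\P$ is invariant under conjugation by $G$. Let $g\in G$ be loxodromic. By Poincar\'e recurrence, almost surely $g^{-n}\psi g^n\to\psi$ along some sequence $n\to+\infty$. If $\psi(g^+)\ne g^+$, this forces $\psi(\xi)=g^-$ for all $\xi\ne g^-$, which is absurd. So $\psi$ fixes the dense set of attracting points.
\end{proof}

\section{Shortening a coupling}
\label{SectionShortening}

\begin{proposition}
\label{PropositionShort}
There are constants $p>1$ and $\Lambda\ge 1$, depending only on $G$ and $S$, such that every symmetric coupling has a gauge with $\|F\|_p\le\Lambda$.
\end{proposition}

Here is the idea. The edges whose images pass near a given point $z$ of the target form a finite set. Seen from most points and at most scales, a finite set lies in at most two directions. Since two points do not separate $\bdy G$, the remaining directions are all mapped to one side of $z$. A majority vote among directions therefore moves the image of an edge away from $z$.

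\subsection{Branch points of finite sets}
Say that $x\in G$ is a \emph{$(D,N)$-branch point} of $A\subset G$ if $A$ has three disjoint subsets, each with at least $N$ elements, such that $(u|v)_x\le D$ whenever $u,v$ lie in different subsets.

\begin{lemma}
\label{LemmaBranch}
For each $D$ there is $C_D$ such that a finite set $A$ has at most $C_D|A|/N$ $(D,N)$-branch points.
\end{lemma}

\begin{proof}
Keep each point of $A$ independently with probability $1/N$. A $(D,N)$-branch point of $A$ is a $(D,1)$-branch point of the sample with probability at least $(1-1/e)^3$. So we may assume that $N=1$. In this proof constants may depend on $D$.

Fix $o\in A$, and call $d(o,\cdot)$ the \emph{level}. In a geodesic spanning tree rooted at $o$, take the union of the paths from $o$ to the points of $A$. Cut it, at its vertices of valence at least three and at the points of $A$, into at most $2|A|$ arcs.

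Let $x$ be a branch point. At most one of its three witnesses has large Gromov product with $o$ at $x$. So there are $u,v\in A$ such that $x$ is within $C$ of the paths to $u$ and to $v$, and the level of $x$ is within $C$ of $(u|v)_o$.

Let $C'$ be large. At most a constant times $|A|$ points $x$ lie within $C'$ of an endpoint of an arc. For any other $x$, the two paths pass $x$ along arcs $\alpha,\beta$ which extend far on both sides of $x$. The Gromov product at $o$ of the terminal points of $\alpha$ and $\beta$ is then within $C$ of $(u|v)_o$. Hence the pair $(\alpha,\beta)$ determines $x$ up to bounded distance.

Suppose that the initial point of $\alpha$ has level at least that of the initial point of $\beta$. This level is less than $(u|v)_o$, so $\beta$ passes within $C$ of the initial point of $\alpha$. Thus each $\alpha$ occurs with boundedly many $\beta$.
\end{proof}

\subsection{Detours}
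Fix geodesic rays $\gamma_1,\dots,\gamma_5$ from $1$ to distinct points $\xi_1,\dots,\xi_5\in\bdy G$.

\begin{lemma}
\label{LemmaDetour}
There are positive integers $D,W,\rho_0$ with the following property. Let $\rho\ge\rho_0$ and $U=\{v:|d(1,v)-\rho|\le W\}$. Let $A\subset G$, and suppose that $A\cap U$ does not contain three points with pairwise Gromov products at most $D$. Then for each $a\in S$, and for any three-element sets $I,J\subset\{1,\dots,5\}$, there are $i\in I$ and $j\in J$ such that an edge path in $U-A$ joins $\gamma_i(\rho)$ to $a\gamma_j(\rho)$.
\end{lemma}

\begin{proof}
Choose $\eta>0$ so that an $\eta$-ball in $\bdy G$ contains at most one $\xi_i$ and, for each $a\in S$, at most one $a\xi_j$.

We claim that there is $\eta'>0$ such that, for any $\zeta_1,\zeta_2\in\bdy G$, any two points outside the $\eta$-balls about $\zeta_1,\zeta_2$ lie in a connected set missing the $\eta'$-balls. If not, take a sequence of counterexamples with $\eta'\to0$ in which all four points converge. The complement of the limits of $\zeta_1,\zeta_2$ is a connected open subset of a Peano continuum. So it contains a path joining the other two limits. By local connectivity, this contradicts the choice of the sequence.

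By hypothesis, there are at most two points of $A\cap U$ such that each point of $A\cap U$ has Gromov product greater than $D$ with one of them. If $D$ and $\rho_0$ are large, it follows that $A\cap U$ lies within $\varrho$-distance $\eta'/3$ of two points $\zeta_1,\zeta_2\in\bdy G$. Choose $i\in I$ and $j\in J$ with $\xi_i$ and $a\xi_j$ outside the two $\eta$-balls. Let $Z$ be a connected set containing them and missing the $\eta'$-balls.

The points at distance $\rho$ along geodesic rays from $1$ to $Z$ form a $C$-coarsely connected set. This set comes within $C$ of $\gamma_i(\rho)$ and of $a\gamma_j(\rho)$. So these two points are joined by an edge path within a bounded distance $W$ of it. For large $\rho_0$ the path lies within $\varrho$-distance $\eta'/3$ of $Z$, and hence misses $A$.
\end{proof}

Enlarge $\rho_0$ so that it is much bigger than $D+W$. Put $\rho_k=\rho_0+3Wk$, and let $U_k$ be the corresponding disjoint annuli. Say that $A$ \emph{branches at $(x,k)$} if $A\cap xU_k$ contains three points whose pairwise Gromov products at $x$ are at most $D$.

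Suppose this happens for $j$ values of $k$. For at least $j/C$ of them, the geodesics from $x$ to the three points have the same initial segments of length $D+C$. Then $x$ is a $(D+C,\lceil j/C\rceil)$-branch point. By Lemma~\ref{LemmaBranch} there are at most $C|A|/j$ such $x$. Summing over $j$, we get for $K\ge2$
\begin{equation}
\label{Carleson}
\sum_{k=1}^K\#\{x\in G: A\text{ branches at }(x,k)\}\le C|A|\log K .
\end{equation}

\subsection{Proof of Proposition~\ref{PropositionShort}}
Consider the least integer $M$ such that $\phi$ and $\phi^{-1}$ are both represented by $(M,M)$-quasi-isometries. It is a Borel function of $\phi$, invariant under inversion and under both actions. So it suffices to treat couplings on which it is constant, and then to patch the resulting gauges together. Such a coupling has a gauge $F$ with $\ell_F$ bounded.

Define $F^k(x)$ to be a point minimizing the sum of the distances to the five points $F(x\gamma_i(\rho_k))$, chosen equivariantly. Then $F^k$ is a gauge at bounded distance from $F$. Write $\ell=\ell_F(1)$ and $\ell_k=\ell_{F^k}(1)$.

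Fix $a\in S$, and put $m=F^k(1)$ and $m'=F^k(a)$. At least three of the points $u_i=F(\gamma_i(\rho_k))$ satisfy $(u_i|m')_m\le C$, since otherwise moving $m$ towards $m'$ would decrease the sum of distances. Likewise, at least three of the points $v_j=F(a\gamma_j(\rho_k))$ satisfy $(v_j|m)_{m'}\le C$. Let $I$ and $J$ be such triples of indices. Apart from $C$ exceptions, each vertex $z\in[m,m']$ lies within $C$ of $[u_i,v_j]$ for all $i\in I$ and $j\in J$.

Fix a large constant $R_0$, depending only on $G$ and $S$. For $T\ge1$ and $z$ in the target, define the finite set
\begin{multline*}
A_z=\{x:\ \ell_F(x)>T,\text{ and for some }b\in S\\
\text{ a geodesic }[F(x),F(xb)]\text{ passes within }R_0\text{ of }z\}.
\end{multline*}
A point $x$ belongs to at most $C\ell_F(x)$ of these sets, and to none if $\ell_F(x)\le T$.

Let $z\in[m,m']$ be a nonexceptional vertex such that $A_z$ does not branch at $(1,k)$. Lemma~\ref{LemmaDetour} gives $i\in I$, $j\in J$, and an edge path in $U_k-A_z$ whose endpoints are mapped to $u_i$ and $v_j$. Project the geodesic images of its edges to $[u_i,v_j]$. The projections coarsely cover $[u_i,v_j]$, so $z$ is within $C$ of the projection of some $[F(x),F(xb)]$, where $x\in U_k-A_z$ and $b\in S$. There are two cases.
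\begin{itemize}
\item $z$ is within $C$ of the projection of $F(x)$ or of $F(xb)$.
\item $z$ is within $R_0$ of $[F(x),F(xb)]$. Then $\ell_F(x)\le T$, because $x\notin A_z$.
\end{itemize}
For each choice of $i,j,x,b$, at most $CT$ vertices of $[m,m']$ fall into these two cases. Hence for each $K$ there is $B=B(K)\ge1$, independent of $T$ and of the coupling, such that
$$\ell_k\le BT+\#\{z: A_z\text{ branches at }(1,k)\}\qquad(k\le K).$$
Now apply \eqref{MassTransport}, then \eqref{Carleson}, then \eqref{MassTransport} again:
$$\sum_{k\le K}\E(\ell_k-BT)_+\le C\log K\cdot\E'|A_1|\le C\log K\cdot\E\bigl[\ell\,\mathbf 1_{\ell>T}\bigr].$$

Fix $K$ so that $C\log K\le K/16$, and then fix $p\in(1,2]$ so that $B^{p-1}\le2$. Multiply by $T^{p-2}/K$ and integrate over $T\ge1$, using
$$\int_1^\infty(t-BT)_+T^{p-2}\,dT\ge\frac{B^{1-p}t^p}{p(p-1)}-\frac t{p-1},
\qquad \int_1^\infty t\,\mathbf 1_{t>T}\,T^{p-2}\,dT\le\frac{t^p}{p-1}.$$
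The result is
$$\frac1K\sum_{k\le K}\E\ell_k^p\le\frac4K\sum_{k\le K}\E\ell_k+\frac14\E\ell^p .$$
Since $4t\le t^p/2+C$ and all these expectations are finite, some $k$ satisfies $\E\ell_k^p\le\frac12\E\ell^p+C$. Repeating the construction finitely many times gives a gauge with $\E\ell^p\le 2C+1$.
\qed

\section{Reading the boundary map}
\label{SectionReading}

From now on each symmetric coupling is equipped with a gauge given by Proposition~\ref{PropositionShort}. We also consider products of two of them, with the composite gauge. All these gauges satisfy $\|F\|_p\le|S|\Lambda^2$. A random variable is called \emph{tight} if it is tight uniformly over all these couplings, and every choice of constants below is uniform in the same sense. Statements involving $\Fb$ refer to symmetric couplings.

\subsection{Coarse inverses}
The next two lemmas reduce to the fact that $G$ preserves no measure on $\bdy G$, in the manner of Adams \cite{Adams}.

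\begin{lemma}
\label{LemmaFibres}
For each $r$, the cardinality of $F^{-1}B(F(1),r)$ is tight under $\P$. Consequently, for each $\eps$ there is $\eta$ such that a target event with $\P'$-probability less than $\eta$ occurs at the point $F(1)$ with $\P$-probability less than $\eps$.
\end{lemma}

\begin{proof}
Put $A_r(x)=F^{-1}B(F(x),r)$. Take any sequence of couplings, and a countable $G$-invariant base of open sets $O\subset\bar G$. Pass to a subsequence along which the joint law of all the variables $|A_r(x)\cap O|$ and $d(F(x),F(x'))$ converges in $\{0,1,\dots,\infty\}$. Call the limits $N_r(x,O)$ and $d_\infty(x,x')$. The latter are finite. Let
$$E_r=\{\xi\in\bar G: N_r(1,O)=\infty\text{ for all basic }O\ni\xi\},\qquad E=\bigcup_rE_r\subset\bdy G.$$
We have $N_r(x,O)\le N_{r+d_\infty(x,x')}(x',O)$. So $E$ is unchanged if the base point $1$ is replaced by another point, and therefore the law of $E$ is $G$-invariant.

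Let each $x$ which is a $(D,N)$-branch point of $A_r(x)$ send unit mass to $F(x)$. By Lemma~\ref{LemmaBranch}, a point $y$ receives at most $C_D|F^{-1}B(y,r)|/N$. By \eqref{MassTransport}, $\E'|F^{-1}B(1,r)|=|B(1,r)|$. So $1$ is a $(D,N)$-branch point of $A_r(1)$ with probability at most $C_D|B(1,r)|/N$. Letting $N\to\infty$ shows that $|E_r|\le2$ almost surely. The sets $E_r$ increase, so $|E|\le2$.

The expected counting measure of $E$ is a finite invariant measure on $\bdy G$. Hence $E$ is almost surely empty. By compactness of $\bar G$, finitely many basic sets with $N_r(1,O)<\infty$ cover $\bar G$. This proves tightness.

For the last assertion, \eqref{MassTransport} bounds the probability in question by $\P(|A_0(1)|>N)+N\eta$.
\end{proof}

\begin{lemma}
\label{LemmaInverse}
For each $s$, the variable $\max\{d(1,\Fb(z)):z\in B(F(1),s)\}$ is tight under $\P$.
\end{lemma}

\begin{proof}
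The diameter of $\Fb(B(1,s))$ is tight under $\P'$. By Lemma~\ref{LemmaFibres}, the diameter of $\Fb(B(F(1),s))$ is tight under $\P$. So it suffices to treat $s=0$.

Put $T=\Fb F$. By what we just showed, $d(T(1),T(a))$ is tight for each $a\in S$. The law of $T(a)$ is the translate by $a$ of the law of $T(1)$. So in any weak limit of the laws of $T(1)$ on $\bar G$, the part on $\bdy G$ is $G$-invariant, and hence zero.
\end{proof}

By symmetry, both lemmas also hold with $F,\P$ and $\Fb,\P'$ exchanged.

\subsection{Images of random rays}

\begin{lemma}
\label{LemmaWalk}
There is $c>0$ with the following property. Choose $\omega$ under $\P$, and let $(w_n)$ be an independent random walk. For each $\eps$ there is $N$ such that, with probability at least $1-\eps$,
$$\bigl(F(w_n)\,\big|\,\phi(w_\infty)\bigr)\ge cn-C\qquad\text{for all }n\ge N.$$
\end{lemma}

\begin{proof}
Fix $\beta$ with $\sum_ye^{-\beta d(1,y)}<\infty$, and put $V(y)=\sum_xe^{-\beta d(F(x),y)}$. By \eqref{MassTransport}, $\E'V(1)\le C$. So $V(F(1))$ is tight under $\P$, by Lemma~\ref{LemmaFibres}. Recall that $F(1)=1$. Given $\omega$, the probability that $d(1,F(w_n))\le2cn$ is at most $V(1)e^{2\beta cn}q^n$. Choose $c$ so that this is summable in $n$.

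By Markov's inequality, the probability that $d(F(w_n),F(w_{n+1}))>cn$ is at most $Cn^{-p}$, which is also summable.

So for large $N$, with probability at least $1-\eps$, we have $(F(w_n)|F(w_{n+1}))\ge cn$ for all $n\ge N$. Sum the visual distances between consecutive points, and use that $F(w_n)\to\phi(w_\infty)$.
\end{proof}

Let $\delta_1$ be a large constant depending only on $G$ and $S$. Say that $\xi\in\bdy G$ is \emph{$(r,R)$-readable at $x$} if there is a geodesic ray $\gamma$ from $F(x)$ to $\phi(\xi)$ such that, for at least $90\%$ of the integers $t\in[R,2R]$, every $z\in B(\gamma(t),\delta_1)$ satisfies $(\Fb(z)|\xi)_x\ge r$. For fixed $\omega$ and $x$, this is a closed condition on $\xi$.

Suppose that $\xi$ is readable at $x$ and $\xi'$ is readable at $x'$. Suppose also that $d(x,x')\le s$ and $d(F(x),F(x'))\le s$, where $R\ge100(s+C)$. Then
\begin{equation}
\label{Readable}
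\bigl(\phi(\xi)\,\big|\,\phi(\xi')\bigr)_{F(x)}\ge3R\quad\Longrightarrow\quad(\xi|\xi')_x\ge r-s-C .
\end{equation}
Indeed, the two rays fellow travel over the relevant range of times, with a time shift of at most $s+C$. So some $z$ serves for both $\xi$ and $\xi'$.

To each symmetric coupling associate the law of $\phi(w_\infty)$, with $\phi$ chosen under $\P$. Let $\mathcal P$ be the weakly closed convex hull of these probability measures on $\bdy G$. It contains $\nu_0$, which arises from counting measure on $G$ with the identity gauge.

\begin{lemma}
\label{LemmaReadable}
Given $r$ and $\eps$, the following holds for all sufficiently large $R$. Choose $\omega$ under $\P$ in any symmetric coupling, and choose $\xi$ independently with any law in $\mathcal P$. Then $\xi$ is $(r,R)$-readable at $1$ with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
Readability is a closed condition. So we may assume that $\xi=\phi_1(w_\infty)$, where $\phi_1$ comes from an independent symmetric coupling with gauge $F_1$. Put $z_j=F_1(w_j)$ and $y_j=F(z_j)$, so that $z_0=y_0=1$. The increments $e_j=d(y_j,y_{j+1})$ are uniformly bounded in $L^p$.

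Let $s$ be large. Call $j$ \emph{bad} if $e_j>s$, or if some $z\in B(y_j,4s)$ has $d(\Fb(z),z_j)>s'$. Since $z_j$ is independent of $\omega$, Lemma~\ref{LemmaInverse} allows us to choose $s'$ so that each $j$ is bad with probability at most $C/s$. By H\"older's inequality,
$$\E\bigl[(1+e_j)\mathbf 1_{j\text{ bad}}\bigr]\le\eta(s),\qquad\text{where }\eta(s)\to0\text{ as }s\to\infty.$$

Apply Lemma~\ref{LemmaWalk} to $F_1$ and to $FF_1$. We obtain $N$ such that, with probability at least $1-\eps/2$, both $(z_j|\xi)$ and $(y_j|\phi(\xi))$ are at least $cj-C$ for all $j\ge N$. Enlarge $N$ so that $cN-C\ge r+s'$, and declare all $j<N$ to be bad as well.

Let $\gamma$ be a geodesic ray from $1$ to $\phi(\xi)$. Let $n=\lceil(2R+C)/c\rceil$, and let $\alpha$ be the broken geodesic through $y_0,\dots,y_n$. On the event above, the projection of $\alpha$ to $\gamma$ coarsely covers $\gamma[0,2R]$. So for each integer $t\le 2R$, the point $\gamma(t)$ is within $C$ of the projection of a vertex $v$ on some $[y_j,y_{j+1}]$. There are three cases.
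\begin{itemize}
\item $j$ is bad. This accounts for at most $C\sum_{j<n,\ j\text{ bad}}(1+e_j)$ values of $t$.
\item $d(v,\gamma)>2s$. Cut $\alpha$ into at most $|\alpha|/s+1$ pieces of length at most $s$. A piece containing such a $v$ has projection of diameter at most $C$. So this accounts for at most $C(|\alpha|/s+1)$ values of $t$.
\item $j$ is not bad and $d(v,\gamma)\le2s$. Then $B(\gamma(t),\delta_1)\subset B(y_j,4s)$. Each $z$ in this ball has $d(\Fb(z),z_j)\le s'$, and hence $(\Fb(z)|\xi)\ge r$.
\end{itemize}
The bounds in the first two cases have total expectation at most $C(\eta(s)+1/s)R+CN$. Choose $s$ large, and then $R$ large. By Markov's inequality, these two cases account for fewer than $R/10$ values of $t$, with probability at least $1-\eps/2$.
\end{proof}

\begin{corollary}
\label{CorollaryTriples}
Let $\lambda$ be a probability measure on $\Theta$ whose three marginals lie in $\mathcal P$. Choose $\theta$ with law $\lambda$, and choose $\phi$ independently under $\P$ in a symmetric coupling. Then $\phi(\theta)$ is tight in $\Theta$.
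\end{corollary}

\begin{proof}
For large $r$, and then large $R$, with high probability the three coordinates of $\theta$ are $(r,R)$-readable at $1$ and have pairwise Gromov products less than $r-C$. By \eqref{Readable}, their images then have pairwise Gromov products less than $3R$.
\end{proof}

\section{Building a locally compact group}
\label{SectionGroup}

\begin{proposition}
\label{PropositionUniform}
The support of a symmetric coupling lies in a uniform subgroup of $\QI(G)$.
\end{proposition}

Fix a symmetric coupling $\mu$ for the rest of this section.

\subsection{A stationary measure on triples}
Choose $\theta$ with law $\nu_0^3$, and choose $\phi$ independently under $\P$ in $\mu^n$. Let $\lambda_n$ be the law of $\phi(\theta)$. By Corollary~\ref{CorollaryTriples} the measures $\lambda_n$ are tight on $\Theta$. Let $\lambda$ be a limit point of their Ces\`aro averages. Its marginals lie in $\mathcal P$. Put
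$$\nu=\sum_{x\in G}x_*\lambda .$$
This is a $G$-invariant Radon measure on $\Theta$.

For a continuous $G$-invariant function $f$ on $\Theta$, define $\Pi f(\theta)=\E f(\phi(\theta))$, using $\mu$. This function is again continuous and $G$-invariant. We have $\lambda_n(f)=\nu_0^3(\Pi^nf)$, and so $\lambda(\Pi f)=\lambda(f)$. By \eqref{MassTransport}, this says that $\nu$ is \emph{stationary}:
\begin{equation}
\label{Stationary}
\E'\,\phi_*\nu=\nu .
\end{equation}

\begin{lemma}
\label{LemmaLusin}
Let $f\in C_c(\Theta)$ take values in $[0,1]$, and let $\eps>0$. There is a finite set $\mathcal F$ of compactly supported Borel functions $\Theta\to[0,1]$ such that, in every symmetric coupling,
$$\P'\Bigl(\min_{u\in\mathcal F}\int|u\circ\phi-f|\,d\nu\le\eps\Bigr)\ge1-\eps .$$
\end{lemma}

\begin{proof}
Recall that $\phi$ is normalized by $\Fb(1)=1$. Regard $\nu$ as the image of the measure $\tilde\nu$ on pairs $(x,\theta)$ which, for each $x\in G$, gives $\theta$ the law $x_*\lambda$.

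Consider a set $\mathcal B$ of triples $(\omega,x,\theta)$ which is invariant under both actions of $G$. Define its \emph{size} to be $\E\,\lambda\{\theta:(\omega,1,\theta)\in\mathcal B\}$. Suppose that $\mathcal B$ has size $\eta$. Let $Q\subset\Theta$ be compact, and let $C_Q$ bound the number of translates of $Q$ containing a point. By \eqref{MassTransport} and by invariance of $\P$, respectively,
\begin{equation}
\label{Size}
\E'\,\tilde\nu\bigl(\mathcal B_\omega\cap\{\phi(\theta)\in Q\}\bigr)\le C_Q\eta,
\qquad
\E\,\tilde\nu\bigl(\mathcal B_\omega\cap\{\theta\in Q\}\bigr)\le C_Q\eta .
\end{equation}
The second integrand is the value of a source variable at the point $\Fb(1)=1$. So by Lemma~\ref{LemmaFibres}, applied to $\Fb$, it is also small with high $\P'$-probability when $\eta$ is small.

By Corollary~\ref{CorollaryTriples} and Lemma~\ref{LemmaInverse}, for each $\eta$ there are a compact set $Q_0\subset\Theta$ and a number $s$ such that
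\begin{equation}
\label{Nice}
\theta\in xQ_0,\qquad\phi(\theta)\in F(x)Q_0,\qquad d(x,\Fb F(x))\le s
\end{equation}
outside a set of size $\eta$.

\emph{Step 1.} If $\theta\in\supp f$ and \eqref{Nice} holds, then $x$ lies in a fixed finite set. For such $x$, the point $F(x)$ is tight under $\P'$, by Lemma~\ref{LemmaInverse} with the roles exchanged. Using the second estimate of \eqref{Size}, we obtain a compact set $Q$ such that
$$\nu\bigl(\supp f-\phi^{-1}Q\bigr)\le\eps/3$$
with $\P'$-probability at least $1-\eps/3$.

\emph{Step 2.} Now take $\eta$ much smaller than $\eps^2/C_Q$, and choose $Q_0$ and $s$ afresh for this $\eta$. If \eqref{Nice} holds and $\phi(\theta)\in Q$, then $F(x)$ lies in a fixed ball $B(1,s_1)$. With $\P'$-probability at least $1-\eps/3$, the map $\Fb$ sends this ball into a fixed ball. On this event all such $x$ lie in a fixed ball $B(1,s_2)$, and all such $\theta$ lie in a fixed compact set.

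Call $(x,\theta)$ \emph{nice} if \eqref{Nice} holds and the three coordinates of $\theta$ are $(r,R)$-readable at $x$. Here $r$ is chosen large, and then $R$ large. By Lemma~\ref{LemmaReadable}, the pairs that are not nice form a set of size at most $2\eta$.

Partition $Q$ into finitely many Borel cells which are very small in terms of $R$ and $s_1$. By \eqref{Readable} and the uniform continuity of $f$, on the event above the values of $f$ at two nice pairs whose images lie in the same cell differ by at most $\eta$.

Let $\mathcal F$ consist of the functions to $[0,1]$ which vanish off $Q$, and which on each cell are constant and equal to a multiple of $\eta$. Then some $u\in\mathcal F$ satisfies $|u(\phi(\theta))-f(\theta)|\le2\eta$ for all nice pairs with $\phi(\theta)\in Q$. Hence
$$\int_{\phi^{-1}Q}|u\circ\phi-f|\,d\nu\le2\eta\,\nu(\phi^{-1}Q)+\tilde\nu\{\text{not nice},\ \phi(\theta)\in Q\}.$$
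By the first estimate of \eqref{Size}, the right side has $\P'$-expectation at most $4C_Q\eta$. So it is at most $\eps/3$ with $\P'$-probability at least $1-\eps/3$. Step 1 bounds the integral over the complement of $\phi^{-1}Q$.
\end{proof}

\subsection{Invariance}
Let $\sigma_1,\sigma_2,\dots$ be independent elements of $\QI(G)/G$, each chosen under $\P'$ in $\mu$. Let $\psi_0=1$, and let $\psi_n$ be the normalized representative, in the coupling $\mu^n$, of the coset $\psi_{n-1}\sigma_n$. Then $\psi_n$ has the law $\P'$ of $\mu^n$, and it is independent of $\sigma_{n+1}$.

\begin{lemma}
\label{LemmaInvariant}
The support of $\mu$ preserves $\nu$.
\end{lemma}

\begin{proof}
Let $f$, $\eps$ and $\mathcal F$ be as in Lemma~\ref{LemmaLusin}, and write $\sigma=\sigma_{n+1}$. For $u\in\mathcal F$, the sequence $(\psi_n)_*\nu(u)$ is a nonnegative martingale, by \eqref{Stationary}. It therefore converges almost surely, so
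$$\sigma_*\nu(u\circ\psi_n)-\nu(u\circ\psi_n)\to0$$
in probability, simultaneously for all $u\in\mathcal F$.

With probability at least $1-\eps$, there is $u\in\mathcal F$, depending only on $\psi_n$, such that $\nu(|u\circ\psi_n-f|)\le\eps$. By \eqref{Stationary}, the conditional expectation of $\sigma_*\nu(|u\circ\psi_n-f|)$ given $\psi_n$ is then at most $\eps$ as well. So for large $n$,
$$|\sigma_*\nu(f)-\nu(f)|\le2\eps+\sqrt\eps$$
with probability at least $1-2\eps-\sqrt\eps$.

The law of the left side does not depend on $n$ or $\eps$. Hence $\sigma_*\nu(f)=\nu(f)$ almost surely. Using countably many $f$, we get $\sigma_*\nu=\nu$ almost surely. Finally, the stabilizer of $\nu$ is closed in $\Homeo(\bdy G)$.
\end{proof}

\subsection{Haar measure}
Let $\mathcal U$ be the unitary group of $L^2(\Theta,\nu)$. It is a Polish group in the strong topology. The stabilizer of $\nu$ in $\Homeo(\bdy G)$ has a continuous representation $\tau$ in $\mathcal U$. Let $H$ be the closed subgroup generated by $\tau(\supp\mu)$. It contains $\tau(G)$, because $\supp\mu$ is invariant under $G$.

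The support of $\nu$ projects onto $\bdy G$, by minimality, so $\tau$ is injective on $G$. Since $G$ acts properly on $\Theta$, the group $\tau(G)$ is discrete. We identify it with $G$.

\begin{lemma}
\label{LemmaHaar}
$H$ is locally compact, and $G$ is a lattice in $H$.
\end{lemma}

\begin{proof}
We first show that $\tau(\psi_n)$ is tight in $H$. Let $f$ be as in Lemma~\ref{LemmaLusin}. Since $\psi_n$ preserves $\nu$, that lemma says that with high probability $f\circ\psi_n^{-1}$ is close in $L^1$ to a fixed finite set. The functions are bounded, so the same holds in $L^2$.

The same is true of $f\circ\psi_n$. Indeed, by inversion symmetry it holds for $f\circ\phi$ when $\phi$ is chosen under $\P$ and normalized by $F(1)=1$. By Lemma~\ref{LemmaFibres}, applied to $\Fb$, it then holds for $f\circ y^{-1}\psi_n$, where $y=F_{\psi_n}(1)$. The point $y$ is tight by Lemma~\ref{LemmaInverse}, so it remains only to apply this to finitely many translates of $f$.

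A set $\mathcal S\subset\mathcal U$ is relatively compact as soon as $\mathcal Sf$ and $\mathcal S^{-1}f$ are totally bounded for all $f$ in a set with dense span. Using countably many $f$ and summable error probabilities, we conclude that $\tau(\psi_n)$ is tight.

Let $m$ be a limit point of the Ces\`aro averages of the laws of $\tau(\psi_n)G$ on $H/G$. It is a $G$-invariant probability measure. Since $\mu^{n+1}$ is the product of $\mu$ and $\mu^n$, we have $\E'\,\tau(\phi)_*m=m$. So for each bounded continuous function $f$ on $H/G$, the sequence $\tau(\psi_n)_*m(f)$ is a bounded martingale, and its increments tend to zero.

Pass to a subsequence along which $\tau(\psi_n)$ converges in law to a random element $h\in H$. Let $\sigma$ be an independent copy of $\sigma_1$. Then $h_*\tau(\sigma)_*m(f)=h_*m(f)$ almost surely. Using countably many $f$ that separate measures, and then cancelling $h$, we get $\tau(\sigma)_*m=m$ almost surely. Hence $m$ is $H$-invariant.

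Since $G$ is discrete, $m$ lifts to a nonzero left invariant Borel measure on $H$ which is finite on some neighborhood $V$ of the identity. By separability, it is positive on all nonempty open sets. Let $V_1$ be a symmetric neighborhood of the identity with $V_1^2\subset V$. For any neighborhood $V_2\subset V_1$ of the identity, a family of disjoint translates $vV_2$ with $v\in V_1$ must be finite. So $V_1$ is totally bounded in the left uniformity and, being symmetric, in the right one too. A Polish group is complete in its two-sided uniformity. Hence $H$ is locally compact, and the measure $m$ shows that $G$ is a lattice.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropositionUniform}]
By Lemma~\ref{LemmaHaar} and Theorem~\ref{TheoremBFS}, $G$ is a uniform lattice in $H$. Theorem~\ref{TheoremFurman} gives a continuous homomorphism $\chi\colon H\to\QI(G)$ which has uniform image and is the identity on $G$. The maps $\phi\mapsto\phi$ and $\phi\mapsto\chi(\tau(\phi))$ are both equivariant. By Lemma~\ref{LemmaUnique} they agree $\mu$-almost everywhere. So $\supp\mu$ lies in the closure of $\chi(H)$, which is uniform.
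\end{proof}

\section{The maximal group and its lattices}

\begin{proof}[Proof of Theorem~\ref{TheoremMeasures}]
Let $\Gh$ be the closed subgroup of $\Homeo(\bdy G)$ generated by the supports of all symmetric couplings. By second countability, the supports of countably many couplings $\mu_1,\mu_2,\dots$ already generate a dense subgroup of $\Gh$. The measure $\sum_i2^{-i}\mu_i$ is again a symmetric coupling. By Proposition~\ref{PropositionUniform}, $\Gh$ is uniform.

Now take any nonzero measure as in the theorem. Adding its image under inversion and rescaling gives a symmetric coupling. So the measure is supported in $\Gh$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremMaximal}]
Counting measure on $G$ is a symmetric coupling, so $G<\Gh$. Since $\Gh$ is closed and uniform, (1) follows.

Suppose that a uniform subgroup contains $G$. Its closure has $G$ as a uniform lattice, and is therefore unimodular. Applying Theorem~\ref{TheoremMeasures} to its Haar measure shows that it lies in $\Gh$.

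Next let $G_1<G$ have finite index. By the previous paragraph, $\widehat{G_1}$ contains $\Gh$ and every other uniform subgroup containing $G_1$. In particular $\widehat{G_1}$ is a uniform subgroup containing $G$, so it equals $\Gh$. This proves the first assertion.

In (2), the homomorphism exists by Theorem~\ref{TheoremFurman} and the first assertion. It is unique by Lemma~\ref{LemmaUnique}, applied to Haar measure on $L$, and by continuity.

For (3), let $\phi$ be the boundary map of a commensuration. The double coset $G\phi G$ is a finite union of left cosets, and also of right cosets. Apply Theorem~\ref{TheoremMeasures} to counting measure on it.

For (4), note that $\Gh$ is a nonamenable hyperbolic locally compact group. A compact normal subgroup would act trivially on the boundary, so there is no nontrivial one. By \cite{CCMT} (see also \cite{MMS}), such a group is either totally disconnected or an open subgroup of the isometry group of a rank one symmetric space. In the first case, let $Y$ be a Cayley--Abels graph of $\Gh$. In the second case, $\Gh$ is the full isometry group by maximality.
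\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremMostow}]
For (1), the implications (c)$\Rightarrow$(d)$\Rightarrow$(a) are immediate.

Assume (a), and let $L$ be the isometry group of the common geometry. By Theorem~\ref{TheoremMaximal}(2), $L$ acts on $\Theta$ through $\Gh$, properly and cocompactly. Hence so does $G'$, which gives (c).

Assume (c). Then $G'$ is hyperbolic and its boundary is identified with $\bdy G$. Haar measure on $\Gh$ gives (b).

Assume (b), with measure $\mu$. Push forward the quotient of $\mu\times\mu$ by the diagonal action of $G'$, using the map $(\phi,\phi')\mapsto\phi^{-1}\phi'$. The result is a measure as in Theorem~\ref{TheoremMeasures}. By Fubini's theorem, there is $\phi_0$ such that $\phi_0^{-1}\phi'\in\Gh$ for $\mu$-almost every $\phi'$. Since $\mu$ is $G'$-invariant, it follows that $\phi_0^{-1}g'\phi_0\in\Gh$ for all $g'\in G'$. This action of $G'$ on $\Theta$ is proper and cocompact, which gives (c).

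For (2), let $\Gamma_1,\Gamma_2$ be uniform lattices in $\Gh$. They are rigid hyperbolic groups with boundary $\bdy G$. Each $\widehat{\Gamma_i}$ contains $\Gh$, and hence contains $G$. So $\widehat{\Gamma_i}=\Gh$ by maximality.

An isomorphism $\Gamma_1\to\Gamma_2$ is conjugation by its boundary map $\phi\in\QI(G)$, and $\phi$ conjugates $\widehat{\Gamma_1}$ to $\widehat{\Gamma_2}$. Thus $\phi$ normalizes $\Gh$, and both $G$ and $\phi^{-1}G\phi$ are uniform lattices in $\Gh$. Therefore the translate of Haar measure to the coset $\phi\Gh$ satisfies the hypothesis of Theorem~\ref{TheoremMeasures}. It follows that $\phi\in\Gh$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorollaryCommensurator}]
Since $G$ acts faithfully on $\bdy G$, the group $\Comm(G)$ embeds in $\Gh$. Its closure has $G$ as a uniform lattice. This closure is discrete exactly when $G$ has finite index in it.

Suppose that $Y$ is a graph and that $G$ is graphically discrete. Then $\Aut(Y)$ has a compact open normal subgroup. So does its closed subgroup $\Gh$, which is therefore discrete.

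Conversely, suppose that $\Gh$ is discrete. By Theorem~\ref{TheoremMaximal}(2), the isometry group of every model geometry for $G$ is compact-by-discrete. Moreover $G$ has finite index in $\Gh$, so $\Gh$ commensurates $G$, and $\Gh=\Comm(G)$.
\end{proof}

\end{document}
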